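\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\loc}{\mathrm{loc}}

\title[Stable blow up under one reflection]{On stable blow up for the real energy supercritical wave equation under one reflection symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the real scalar equation $u_{tt}-\Delta u=\pm u^p$ with a large odd power, in high dimension. Among data which are odd under one linear reflection, and have no other symmetry, we find a nonempty open set whose solutions blow up in finite time and converge to a discretely self-similar profile. For the defocusing sign this gives stable blow up. For the focusing sign it gives a stable singularity which is neither of ODE type nor self-similar. The proof uses no computer assistance.
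\end{abstract}

\maketitle

\textbf{Keywords:} Semilinear wave equation, Energy supercritical, Defocusing, Discrete self-similarity, Stable blow up

\section{Introduction}

\subsection{Setting of the problem}
Let $p$ be an odd integer and $\iota\in\{1,-1\}$. We consider real-valued solutions of
\begin{equation}\label{nlw}
\Box u=\iota u^p,\qquad \Box=\partial_t^2-\Delta,\qquad u:I\times\R^d\to\R .
\end{equation}
The equation is focusing for $\iota=1$ and defocusing for $\iota=-1$. It is invariant under the Poincar\'e group and under
$$u\mapsto\lambda^\alpha u(\lambda\,\cdot),\qquad \alpha=\frac2{p-1}.$$
It is energy supercritical when $s_c=\frac d2-\alpha>1$. We ask which of its singularities survive a perturbation of the data.

In the focusing case, ODE blow up is stable \cite{DS,O}, and radial simulations in three dimensions indicate that it is generic \cite{BCT}. Nonconstant self-similar profiles were constructed in \cite{BMW,DD}. Kim \cite{K} constructed a sequence of them which concentrates a soliton. Adapting \cite{MRRS}, Kim also proved their nonradial stability in dimension three up to finitely many unstable directions. The explicit profile of \cite{GS} is stable in codimension one.

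In the defocusing case even the existence of blow up was long open \cite{Bo}. Tao \cite{T2} obtained it for systems with a designed potential. Shao, Wei and Zhang \cite{SWZ1} and Buckmaster and Chen \cite{BC} obtained it for complex-valued solutions. Real-valued blow up was proved in October 2026 by two methods. Cadiot, Ionescu and Palasek \cite{CIP} constructed discretely self-similar profiles with computer assistance, and Shao, Wei and Zhang \cite{SWZ2} used imploding fluids. Both papers construct particular solutions, and \cite{CIP} raises the question of stability. For the complex defocusing Schr\"odinger equation with a large power, an open set of blow up data is obtained in \cite{OAI}.

In both cases the obstacle to a stability theorem is the presence of unstable modes. We construct a profile whose unstable modes all grow more slowly than a translation, within the class of data odd under one reflection. We then show that such modes stop being an obstacle when enough space dimensions are added.

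\subsection{Existence of discretely self-similar profiles}
Throughout the paper
$$k=28,\qquad n=2k,\qquad x=(x',x'')\in\R^k\times\R^k .$$
For $d=n+m$ we write the points of $\R^d$ as $(x,y)$ with $y\in\R^m$. We call a function \emph{odd} if it changes sign under the reflection
$$\sigma(x',x'',y)=(x'',x',y).$$
Let $\C_d=\{|(x,y)|\le-t\}$ be the backward light cone of the origin, and let $\C=\C_n$. Let $I(r)=\int_{\mathbb S^{k-1}}e^{r\omega_1}d\omega$, where $d\omega$ is the uniform probability measure.

\begin{theorem}[The profile]\label{thm1}
For both signs $\iota$ and all sufficiently large odd $p$, there exist $L=L_p>1$ and an odd solution $U\in C^\infty(\C\setminus\{0\})$ of \eqref{nlw} in dimension $n$ such that
\begin{equation}\label{dss}
U(t/L,x/L)=\iota L^\alpha U(t,x).
\end{equation}
As $p\to\infty$ we have $L/p\to1$, and $U$ converges uniformly on $\C\cap\{-2\le t\le-1\}$ to a positive multiple of
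$$e^t\big(I(|x'|)-I(|x''|)\big).$$
In particular, $U$ is nonzero and is not self-similar.
\end{theorem}

\subsection{Non-linear stability}
Theorem \ref{thm1} serves to prove the following, which is our main result. We regard $U$ as a function on $\C_d\setminus\{0\}$ which does not depend on $y$.

\begin{theorem}[Stable blow up]\label{thm2}
For both signs $\iota$ and all sufficiently large odd $p$, there exists $d_0(p)$ with the following property. For every $d\ge d_0(p)$ there exist odd data $f_*\in C_c^\infty(\R^d)^2$ and $\varepsilon_*>0$ such that every odd pair $f$ with
$$\|f-f_*\|_{H^{2d+4}\times H^{2d+3}(\R^d)}<\varepsilon_*$$
generates a solution $u$ of \eqref{nlw} with finite forward time of existence.

More precisely, there exist $A,\vartheta>0$ and a Poincar\'e transformation $g=g_f$ such that $u\circ g$, continued from a neighbourhood of the initial slice, is defined on $\C_d\cap\{-A\le t<0\}$ and satisfies
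\begin{equation}\label{conv}
|t|^\alpha\sup_{|(x,y)|\le|t|}|u\circ g-U|\lesssim|t|^\vartheta\qquad\text{as }t\uparrow0 .
\end{equation}
\end{theorem}

\noindent{\bf Comments on the results}

\smallskip\noindent
\emph{1. The defocusing equation.} Data with global smooth solutions are not dense among odd data. Every probability measure with full support on the odd subspace of $H^{2d+4}\times H^{2d+3}$ gives positive probability to blow up. We know of no earlier stability theorem for real scalar defocusing blow up in the literature.

\smallskip\noindent
\emph{2. The focusing equation.} In the odd class, ODE blow up is not the only stable singularity. For either sign, \eqref{conv} describes the solution in one backward cone. We do not claim that its vertex is the earliest singular point.

\smallskip\noindent
\emph{3. What is not proved.} We do not obtain an open set of data without any symmetry. The profile $U$ has an even mode which grows faster than a translation (see the end of Section \ref{sec:spec}), and the reflection is there to exclude it. No rotational symmetry is imposed on the perturbations. The results also require $p$ and $d$ to be large, and $d_0(p)$ is not explicit.

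\smallskip\noindent
\emph{4. The mechanism.} For large $p$ the nonlinearity acts only where $|u|$ is close to $1$. The free wave in Theorem \ref{thm1}, suitably normalized, reaches $\pm1$ in $\C$ exactly on two spheres lying on the boundary of the cone. These spheres emit very weak waves of frequency about $p$. The emitted waves focus at the vertex and rebuild the same free wave at scale $1/p$. The large exponent limit was studied in one dimension by Tao \cite{T1}, and a large power is also the perturbative parameter in \cite{OAI}.

\smallskip\noindent
\emph{5. Removing the instabilities.} Let $\psi$ be a mode whose Floquet multiplier $\mu$ satisfies $1\le|\mu|<L$. Then $y_i\psi$ has multiplier $\mu/L$ and is stable. Translating $y_i\psi$ in the variable $y_i$ produces $\psi$, so one extra variable can cancel one unstable mode.

Extra variables are used in \cite{CIP,SWZ2} to transfer existence to higher dimensions. The transverse stability of a lower dimensional profile, in finite codimension, is studied for the heat equation in \cite{MRS}. Interpreting unstable parameters as symmetries goes back to \cite{MZ}. As in \cite{MRRS,K}, we treat the linearized flow as a compact perturbation of a decaying one.

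\section{Notations}

We write $z=(t,x)$, $\C_d[t_1,t_2]=\C_d\cap\{t_1\le t\le t_2\}$ and $\xi=-t-|x|$. We denote by $u[t]$ the restriction of $(u,\partial_tu)(t)$ to the ball $B_{|t|}$. A function on $\C$ is \emph{symmetric} if it is odd and invariant under $O(k)\times O(k)$. The scaling
$$\Z_Lu=\iota L^{-\alpha}u(\cdot/L)$$
preserves the equation $\Box u=\iota\gamma u^p$ for every constant $\gamma$.

For a large constant $A$, fixed in Section \ref{sec:emit}, let
$$X_d^s=H^s(B_A)\times H^{s-1}(B_A),\qquad s_0=4k,\qquad X=X_n^{s_0}.$$
We identify $h\in X_d^s$ with the free wave on $\C_d[-A,0]$ which has data $h$ at $t=-A$. Extending the data to $\R^d$ shows that the space-time derivatives of $h$ of order at most $s$ are bounded in $L^2(B_{|t|})$. Those of order less than $s-\frac d2$ are bounded pointwise. In particular $X\subset C^{3k-1}(\C[-A,0])$.

We write $\Box^{-1}g$ for the solution of $\Box v=g$ with zero data at $t=-A$. We use the standard Cauchy theory in truncated cones, including uniqueness, persistence of regularity and smooth dependence on the data.

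\section{The limiting profile}

Let $\mathfrak m(r)=e^{-r}I(r)=\int e^{-r(1-\omega_1)}d\omega$. This function decreases to $0$. Let $\varphi(r)=e^{-r}(I(r)-1)$.

\begin{lemma}[The emission radius]\label{lem:R}
The function $\varphi$ has a unique critical point $R$ in $(0,\infty)$. It is a nondegenerate global maximum, $R>2$, and
\begin{equation}\label{null}
I'(R)=I(R)-1 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\varphi$ is positive on $(0,\infty)$ and tends to $0$ at both ends, so it has a maximum. We have $\varphi'=e^{-r}D$ with $D=I'-I+1$. Write $I=\sum a_jr^{2j}$, where $a_j>0$, $a_0=1$, $a_1=\frac1{2k}$ and $a_2=\frac1{8k(k+2)}$. Then
$$D=\sum_{j\ge1}a_jr^{2j-1}(2j-r)>0\qquad\text{for }0<r\le2 .$$
At a zero $r>2$ of $D$, the equation $I''+\frac{k-1}rI'=I$ gives
$$D'=1-\frac{k-1}rI'<1-\frac{k-1}k\Big(1+\frac2{k+2}\Big)<0 .$$
Hence $D$ has only one positive zero, and it is simple.
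\end{proof}

\noindent\underline{\emph{The model wave}}. Define the symmetric free wave
$$w=\frac{e^t\big(I(|x'|)-I(|x''|)\big)}{\varphi(R)} .$$
On $\C$ we have
$$w\le e^{-\xi}\,e^{|x'|-|x|}\,\frac{\varphi(|x'|)}{\varphi(R)}\le1,$$
with $w=1$ exactly on the sphere $\{(-R,R\omega,0):\omega\in\mathbb S^{k-1}\}$. By oddness $w\ge-1$, with equality exactly on the reflected sphere. Moreover $w(0)=0$ and $|w|\le\mathfrak m(|t|)/\varphi(R)$.

Near the first sphere we write $x'=r\omega$ and use the coordinates $(\xi,r,\omega,x'')$. Let
$$\N_+(\eta)=\{0\le\xi\le\eta,\ |r-R|\le\eta,\ |x''|\le\eta\},\qquad\N(\eta)=\N_+(\eta)\cup\sigma\N_+(\eta).$$
In these coordinates $\partial_\xi\log w=-1$. At $(\xi,r,x'')=(0,R,0)$, the Hessian of $\log w$ in $(r,x'')$ is $-\operatorname{diag}(b_1,b_2\operatorname{Id})$, where
$$b_1=-\frac{\varphi''(R)}{\varphi(R)}>0,\qquad b_2=\frac1R+\frac1{k(I(R)-1)}>0 .$$

Fix $\tau\le\frac1{10}$ so that $|w|\le\frac18$ on $\C[-\tau,0]$. Fix $\eta\le\frac\tau2$ so that $w\ge\frac12$ on $\N_+(\eta)$ and the above Hessian is negative definite there. Fix a smooth cutoff $\chi$ on $\C$, invariant under $\sigma$ and $O(k)\times O(k)$, which is supported in $\N(\eta)$ and equals $1$ on $\N(\eta/2)$. The supremum of $|w|$ on $\C\setminus\N(\eta/2)$ is less than $1$.

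\smallskip
\noindent\underline{\emph{Nearby waves}}. For $A>R+1$ and small $\delta=\delta(A)>0$, let
$$\B=\{W\in X:\ W\text{ symmetric},\ \|W-w\|_X\le\delta\}.$$

\begin{lemma}[Geometry of nearby waves]\label{lem:near}
If $\delta(A)$ is small enough, every $W\in\B$ attains its maximum $a_W$ on $\C[-A,0]$ exactly at the points
$$z_W(\omega)=(-R_W,R_W\omega,0),\qquad\omega\in\mathbb S^{k-1},$$
for some $R_W$ close to $R$. With a constant $c>0$ independent of $A$, the function $\hat W=W/a_W$ satisfies
\begin{align}
&\tfrac14\le\hat W\le e^{-c(\xi+(r-R_W)^2+|x''|^2)}\quad\text{on }\N_+(\eta),\label{gauss}\\
&|\hat W|\le1-c\quad\text{off }\N(\eta/2),\qquad|\hat W|\le\tfrac14\quad\text{on }\C[-\tau,0].\label{off}
\end{align}
At $z_W(\omega)$, let $\kappa_W=-\partial_\xi\log W$, and let $-\operatorname{diag}(b_{1,W},b_{2,W}\operatorname{Id})$ be the Hessian of $\log W$ in $(r,x'')$. Then $(a_W,R_W,\kappa_W,b_{1,W},b_{2,W})$ depends continuously on $W\in C^2$ and stays as close as we wish to $(1,R,1,b_1,b_2)$.
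\end{lemma}

\begin{proof}
By choosing $\delta(A)$ we make $\|W-w\|_{C^{3k-1}}$ smaller than any given absolute constant. On $\N_+(\eta)$ the function $\log W$ is then independent of $\omega$, radial in $x''$, and uniformly concave in $(r,x'')$, and $\partial_\xi\log W\le-\frac12$. Taylor's formula and the properties of $w$ give all the claims.
\end{proof}

\section{Construction of the emitted wave}\label{sec:emit}

In this section $W\in\B$ and $p$ is large. We set
$$L=p\kappa_W\in[p/2,2p],\qquad\gamma=\gamma_0(W)\,p^{2-k/2}=\gamma_0(W)\,p^{-12}.$$
The positive function $\gamma_0$ is chosen in the next proof. For a continuous function $b$, define the free wave
\begin{equation}\label{TW}
\T_Wb=\frac1{\varphi(R)}\int\Big[e^{t+\omega\cdot x'}b(z_W(\omega))+e^{t+\omega\cdot x''}b(\sigma z_W(\omega))\Big]d\omega .
\end{equation}
Note that $\T_W\hat W=w$ for every $W\in\B$.

\begin{lemma}[Focusing]\label{lem:focus}
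There is a choice of $\gamma_0$, continuous in the five parameters of Lemma \ref{lem:near}, with the following properties. Let $j\ge0$ be fixed, let $b$ be supported in $\N(\eta)$ with $\|b\|_{C^k}\le1$, and let $V=\Box^{-1}(\gamma\hat W^{p-j}b)$.

\emph{(i)} On $\C[-\tau,0]$ we have $|V|\le C_j\,\mathfrak m(c'p|t|)$, where $C_j$ and $c'>0$ do not depend on $A$.

\emph{(ii)} If $j=1$, then $V(\cdot/L)-a_W^{-1}\T_Wb\to0$ on $\C[-A,0]$ as $p\to\infty$, uniformly in the point, in $W$ and in $b$.
\end{lemma}

\begin{proof}
We treat $b$ supported in $\N_+(\eta)$. The other component is obtained by reflection; in (ii) no sign appears because $p-1$ is even.

\textbf{Step 1} (Representation formula). For $t>0$, the forward fundamental solution in $\R^{1+2k}$ is a positive multiple of $\chi_+^{1/2-k}(t^2-|x|^2)$. Here $\chi_+^a(q)=q_+^a/\Gamma(a+1)$ for $a>-1$, and $(\chi_+^a)'=\chi_+^{a-1}$; see \cite[Section 6.2]{H}.

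Let $z\in\C[-\tau,0]$. Denote the source point by $\tilde z=(\tilde t,\tilde x)$, and its coordinates by $(\xi,r,\omega,\tilde x'')$. On the support of $g=\gamma\hat W^{p-j}b$ we have $1\le t-\tilde t\le R+1$. Integrating by parts $k$ times in $\tilde t$ gives
\begin{equation}\label{rep}
V(z)=c_k\int q_+^{1/2}\,\mathcal D^kg\,d\tilde z,\qquad\mathcal Dg=\partial_{\tilde t}\Big(\frac g{2(t-\tilde t)}\Big),
\end{equation}
where $q=(t-\tilde t)^2-|x-\tilde x|^2$ and $c_k>0$. The measure $d\tilde z$ is a constant multiple of $r^{k-1}d\xi\,dr\,d\omega\,d\tilde x''$.

\textbf{Step 2} (Proof of (i)). By \eqref{gauss},
$$|\mathcal D^kg|\lesssim\gamma p^ke^{-\frac c2p(\xi+(r-R_W)^2+|\tilde x''|^2)}.$$
Let $\theta=\tilde x/|\tilde x|$ and $\ell=|t|-\theta\cdot x\ge0$. Since $|x-\tilde x|\ge|\tilde x|-\theta\cdot x$, we have $q_+\lesssim(\xi-\ell)_+$. The integral in $\xi$ therefore contributes $O(p^{-3/2}e^{-cp\ell/2})$.

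Write $\theta=(\lambda\omega,\theta'')$, where $\lambda$ and $\theta''$ do not depend on $\omega$ and $|\theta''|\le\frac12$. Then $\ell=\ell_0-\lambda\omega\cdot x'$ with $\ell_0\ge|t|/2$. Since $\ell\ge0$ for every $\omega$, we also have $\lambda|x'|\le\ell_0$. Hence
$$\int e^{-cp\ell/2}d\omega\le\mathfrak m(cp\ell_0/2)\le\mathfrak m(cp|t|/4).$$
The integrals in $r$ and $\tilde x''$ contribute $O(p^{-(k+1)/2})$. The total prefactor is $\gamma p^{k-3/2-(k+1)/2}=\gamma_0$, which proves (i).

\textbf{Step 3} (Proof of (ii)). In \eqref{rep}, replace $z$ by $z/L$ with $z\in\C[-A,0]$, and substitute
$$\xi=\frac\beta L,\qquad r=R_W+\frac{\zeta_1}{\sqrt p},\qquad\tilde x''=\frac{\zeta_2}{\sqrt p}.$$
Locally uniformly in $(\beta,\zeta_1,\zeta_2)$, and uniformly in $z$, $W$ and $b$,
\begin{align*}
Lq&=2R_W(\beta+t+\omega\cdot x')+o(1),\\
\frac{\mathcal D^kg}{\gamma p^k}&=\Big(\frac{\kappa_W}{2R_W}\Big)^ke^{-\beta-\frac12b_{1,W}\zeta_1^2-\frac12b_{2,W}|\zeta_2|^2}\,b(z_W(\omega))+o(1).
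\end{align*}
The bounds of Step 2 provide a uniform integrable majorant. Since $t+\omega\cdot x'\le0$,
$$\int_0^\infty(\beta+t+\omega\cdot x')_+^{1/2}e^{-\beta}d\beta=\Gamma(\tfrac32)\,e^{t+\omega\cdot x'}.$$
We conclude that
$$V(z/L)=\gamma_0\,\mathfrak c(W)\int e^{t+\omega\cdot x'}b(z_W(\omega))\,d\omega+o(1),$$
where $\mathfrak c(W)=C_k\kappa_W^{k-3/2}R_W^{-1/2}b_{1,W}^{-1/2}b_{2,W}^{-k/2}$ and $C_k>0$. We choose $\gamma_0=(a_W\varphi(R)\mathfrak c(W))^{-1}$.
\end{proof}

\noindent\underline{\emph{Choice of $A$}}. For $h\in X$ set
$$V_h=\Box^{-1}(\gamma\chi\hat W^{p-1}h),\qquad v=V_{\hat W}.$$
The $C^k$ norm of $\chi\hat W$ is bounded independently of $A$. By Lemma \ref{lem:focus}(i) we can therefore fix $A$ so large that
\begin{equation}\label{vsmall}
|v|\le\tfrac14\qquad\text{on }\C[-\tau,-A/L].
\end{equation}
We then fix $\delta=\delta(A)$. From now on constants may depend on $A$.

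\smallskip
\noindent\underline{\emph{Norms at scale $1/p$}}. For $-A\le t\le-A/L$ let
$$\|f\|_{j,t}=\|f(t,\cdot/p)\|_{H^j(B_{p|t|})},\qquad[f]_t=\|f\|_{s_0,t}+p^{-1}\|\partial_tf\|_{s_0-1,t}.$$
Thus a spatial derivative $\partial^\beta f$ enters through $p^{k-|\beta|}\|\partial^\beta f\|_{L^2(B_{|t|})}$. The energy inequality in the cone, followed by an integration in time, gives
\begin{equation}\label{energy}
[\Box^{-1}g]_t\lesssim\sup_{-A\le t'\le t}\|g\|_{s_0-1,t'}.
\end{equation}
The norm $[f]_{-A/L}$ is uniformly equivalent to $\|f(\cdot/L)[-A]\|_X$.

\begin{proposition}[The emitted wave]\label{prop:emit}
Uniformly for $W\in\B$ and $\|h\|_X\le1$,
\begin{equation}\label{p9}
[V_h]_t\lesssim p^9\quad(-A\le t\le-A/L),\qquad\big\|V_h(\cdot/L)[-A]-a_W^{-1}\T_Wh\big\|_X\to0 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1} (Derivatives of the source). Let $g=\gamma\chi\hat W^{p-1}h$ and $|\beta|\le s_0-1$. By the Leibniz rule, $p^{-|\beta|}\partial^\beta g$ is a finite sum of terms
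$$O(p^{j-|\beta|})\,\gamma\hat W^{p-1-j}b,\qquad0\le j\le|\beta|.$$
Here $b$ is the product of a derivative of $\chi$, a derivative of $h$, and $j$ derivatives of $\hat W$ of positive order. The orders add up to $|\beta|$.

Call a term \emph{regular} if all the derivatives of $h$ and $\hat W$ in $b$ have order at most $2k-3$. Then $b$ is bounded in $C^{k+2}$. By \eqref{gauss}, integrating the Gaussian in its $k$ transverse variables, the term is $O(\gamma p^{-k/4})$ in $L^2(B_{|t|})$.

In any other term $|\beta|-j\ge2k-3$. At most one factor of $b$ has order greater than $3k-1$, so $b$ is bounded in $L^2$. Such a term is $O(\gamma p^{3-2k})$ in $L^2(B_{|t|})$.

It follows that $\|g\|_{s_0-1,t}\lesssim\gamma p^{3k/4}\lesssim p^9$, and \eqref{energy} gives the first claim.

\textbf{Step 2} (Convergence). We have
$$\partial^\beta\big(V_h(\cdot/L)\big)=(p/L)^{|\beta|}\big(\Box^{-1}(p^{-|\beta|}\partial^\beta g)\big)(\cdot/L).$$
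A regular term may be differentiated twice more before applying Lemma \ref{lem:focus}(i). Its contribution is therefore bounded in $C^2(\C[-A,0])$. By the energy inequality, any other term contributes $O(L^k\gamma p^{3-2k})=o(1)$ to the data at $t=-A$, measured in $H^1\times L^2(B_A)$.

Hence, along any sequence with $p\to\infty$, $W\in\B$ and $\|h\|_X\le1$, the data $V_h(\cdot/L)[-A]$ are relatively compact in $X$. The same is true of $a_W^{-1}\T_Wh$, which is bounded in $C^\infty$. The difference is a free wave on $\C[-A,0]$, and it tends to zero uniformly by Lemma \ref{lem:focus}(ii). Its only possible limit in $X$ is zero.
\end{proof}

\section{The matching}

We now control the full equation over one period and match the result with the initial wave. Let $u=u_W$ solve
\begin{equation}\label{gam}
\Box u=\iota\gamma u^p,\qquad u[-A]=\hat W .
\end{equation}
For $h\in X$, with no symmetry assumed, let $\tilde h$ solve $\Box\tilde h=\iota p\gamma u^{p-1}\tilde h$ with $\tilde h[-A]=h$. Set $M_Wh=(\Z_L\tilde h)[-A]$.

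\begin{proposition}[One period]\label{prop:period}
For large odd $p$ and all $W\in\B$, the solution $u_W$ exists on $\C[-A,-A/L]$. As $p\to\infty$, uniformly in $W$,
\begin{gather}
\big\|a_W(\Z_Lu_W)[-A]-w\big\|_X\to0,\qquad\sup_{\C[-A,-\tau]}|u_W-\hat W|\to0,\label{nl}\\
\big\|p^{-1}M_W-a_W^{-1}\T_W\big\|_{X\to X}\to0 .\label{lin}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1} (Local norms). Let $\|f\|_{\loc,t}$ be the supremum of $\|f(t,\cdot/p)\|_{H^{s_0-1}(D)}$ over the sets $D=B(x_0,1)\cap B_{p|t|}$ with $x_0\in B_{p|t|}$. These sets are convex, have diameter at most $2$, and contain a ball of radius $\frac12$. So $H^{s_0-1}(D)$ is an algebra embedded in $L^\infty$, with uniform constants. Summing over a covering gives
\begin{equation}\label{mult}
\|f_1f_2\|_{s_0-1,t}\lesssim\|f_1\|_{\loc,t}\|f_2\|_{s_0-1,t}.
\end{equation}

For $h\in X$, use the pointwise bound for derivatives of order at most $k$ and the $L^2$ bound for the higher ones. This gives
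\begin{equation}\label{slow}
\|h(t,\cdot/p)-h(t,x_0/p)\|_{H^{s_0-1}(D)}\lesssim p^{-1}\|h\|_X,\qquad\|h\|_{\loc,t}\lesssim\|h\|_X .
\end{equation}
In the same way $[h]_{-A/L}\lesssim|h(0)|+p^{-1}\|h\|_X$.

Suppose that $\|f\|_{\loc,t}\le p^{-1}$. By \eqref{slow} and $|\hat W|\le1$, multiplication by $(\hat W+f)(t,\cdot/p)$ has norm at most $1+C/p$ on each $H^{s_0-1}(D)$. Therefore
\begin{equation}\label{power}
\|(\hat W+f)^j\|_{\loc,t}\lesssim1\qquad(0\le j\le p).
\end{equation}

\textbf{Step 2} (The emitted wave is locally small). By finite speed of propagation, $v$ is supported in $\{\xi\le\eta\}$. For $t\le-\tau$ it is thus supported in $\{|x|\ge\tau/2\}$. Any set $D$ which meets the rescaled support has at least $cp^{k-1}$ disjoint images under $O(k)\times O(k)$. Since $v$ is invariant under this group, \eqref{p9} yields
\begin{equation}\label{vloc}
\|v\|_{\loc,t}\lesssim p^{9-(k-1)/2}=p^{-9/2}\qquad(t\le-\tau).
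\end{equation}

\textbf{Step 3} (Bootstrap). Write $u=\hat W+\iota v+e$, so that
$$e=\iota\gamma\,\Box^{-1}(u^p-\chi\hat W^p).$$
Assume that $[e]_{t'}\le p^{-3/2}$ for $t'\le t$. We claim that at these times
\begin{equation}\label{claim}
\|u^{p-1}\|_{\loc,t'}\lesssim1,\qquad\|u^j-\chi\hat W^j\|_{s_0-1,t'}\lesssim p^{10}\quad(j=p-1,\ p).
\end{equation}

First let $t'\le-\tau$. By \eqref{vloc}, the function $f=\iota v+e$ satisfies $\|f\|_{\loc,t'}\le p^{-1}$. We apply \eqref{p9}, \eqref{mult} and \eqref{power} to
$$u^j-\hat W^j=jf\int_0^1(\hat W+\lambda f)^{j-1}d\lambda .$$
By \eqref{off} and the Leibniz rule, the remaining term $(1-\chi)\hat W^j$ has norm $O(p^C(1-c)^p)$.

Now let $t'\ge-\tau$. Then $\chi=0$, and $|u|\le\frac34$ by \eqref{off} and \eqref{vsmall}. Also $\|u\|_{s_0-1,t'}\lesssim p^k$. The Leibniz rule and the Sobolev product estimates give $\|u^j\|_{s_0-1,t'}\lesssim p^C(3/4)^p$. This proves \eqref{claim}.

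By \eqref{energy} and \eqref{claim},
$$[e]_t\lesssim\gamma p^{10}\lesssim p^{-2}.$$
This improves the bootstrap assumption, so $u$ exists up to $t=-A/L$.

Since $\hat W$ is odd, $\hat W(0)=0$, and so $[\hat W]_{-A/L}\lesssim p^{-1}$. Moreover $L^{-\alpha}\to1$. The first limit in \eqref{nl} now follows from \eqref{p9} and $\T_W\hat W=w$. The second follows from \eqref{vloc} and the bound on $e$.

\textbf{Step 4} (The linearized equation). Let $\|h\|_X\le1$ and write $\tilde h=h+\iota pV_h+e'$. Then
$$e'=\iota p\gamma\,\Box^{-1}\Big[(u^{p-1}-\chi\hat W^{p-1})h+u^{p-1}(\iota pV_h+e')\Big].$$
By \eqref{energy}, \eqref{p9}, \eqref{mult}, \eqref{slow} and \eqref{claim},
$$\sup_t[e']_t\lesssim p^{-11}\big(p^{10}+\sup_t[e']_t\big).$$
Hence $[e']_t\lesssim p^{-1}$. Since $[h]_{-A/L}\lesssim1$, \eqref{lin} follows from \eqref{p9}.
\end{proof}

\begin{lemma}[The rescaled free flow]\label{lem:free}
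Let $s\ge d$ and $L>1$. For a free wave $h$, set $Zh=(\Z_Lh)[-A]$. Then $\|Z^j\|_{X_d^s\to X_d^s}\le C_sL^{-j\alpha}$. Consequently, if $h\in X_d^s$, $|\mu|\ge1$ and $(\mu-Z)h\in X_d^{s+1}$, then $h\in X_d^{s+1}$.
\end{lemma}

\begin{proof}
Let $\Lambda=L^j$. A derivative of order $i\le s$ of $h(\cdot/\Lambda)$ has, at $t=-A$, the $L^2(B_A)$ norm
$$\Lambda^{d/2-i}\|\partial^ih(-A/\Lambda)\|_{L^2(B_{A/\Lambda})}.$$
This is $O(\|h\|_{X_d^s})$, by the energy bound if $i\ge d/2$ and by the pointwise bound otherwise. This proves the first claim. For the second, the series $h=\sum_{j\ge0}\mu^{-j-1}Z^j(\mu-Z)h$ converges in $X_d^{s+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Define
$$\Phi(W)=a_W(\Z_Lu_W)[-A].$$
By \eqref{nl} and uniqueness, $\Phi$ maps $\B$ into itself for large $p$. The set $\B$ is convex and compact in $C^0\times C^0(\overline{B_A})$.

The map $\Phi$ is continuous in this topology. Indeed, if $W_i\to W$, then $W_i\to W$ in $C^2$ by interpolation, so $a$, $L$ and $\gamma$ converge. The solutions $u_{W_i}$ are bounded in $C^2$ on their domains, and every subsequential limit solves \eqref{gam}. By uniqueness $\Phi(W_i)\to\Phi(W)$.

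Schauder's theorem gives a fixed point $W_p$. For $u=u_{W_p}$, the fixed point equation reads
$$(\Z_Lu)[-A]=u[-A]=\hat W_p .$$
The data $\hat W_p$ are smooth. Indeed, if $\hat W_p\in X_n^s$, then by persistence of regularity and Duhamel's formula
$$(1-Z)\hat W_p=\big(\Z_L\Box^{-1}(\iota\gamma u^p)\big)[-A]\in X_n^{s+1},$$
and Lemma \ref{lem:free} applies.

The functions $\Z_L^ju$, $j\in\mathbb Z$, have matching Cauchy data. They glue to a smooth solution on $\C\setminus\{0\}$. Multiplying it by $\gamma^{1/(p-1)}$ gives a solution $U$ of \eqref{nlw} which satisfies \eqref{dss}.

By \eqref{nl}, $W_p\to w$ in $X$. Hence $L/p=\kappa_{W_p}\to1$. Since $\gamma^{1/(p-1)}\to1$, we also get $U\to w$ uniformly on $\C[-A,-\tau]$. Finally, $w$ is not homogeneous of degree zero on $\C[-2,-1]$, so $U$ is not self-similar for large $p$.
\end{proof}

\section{Spectrum of the linearized return map}\label{sec:spec}

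For $d=n+m\ge n$ and $h\in X_d^s$, let $\tilde h$ solve $\Box\tilde h=\iota pU^{p-1}\tilde h$ with data $h$ at $t=-A$. Set
$$M_dh=(\Z_L\tilde h)[-A].$$
Thus $M_n=M_{W_p}$. The operator $M_d$ preserves odd functions. Unless stated otherwise we restrict it to them, and we complexify when discussing spectra.

\begin{lemma}[Compactness]\label{lem:compact}
Let $s\ge d$. The spectrum of $M_d$ in $\{|\mu|>L^{-\alpha}\}$ consists of isolated eigenvalues of finite algebraic multiplicity. The generalized eigenvectors with $|\mu|\ge1$ are smooth on $\overline{B_A}$.
\end{lemma}

\begin{proof}
By Duhamel's formula, $M_d-Z$ is bounded from $X_d^s$ to $X_d^{s+1}$, and is therefore compact on $X_d^s$. By Lemma \ref{lem:free}, the spectral radius of $Z$ is at most $L^{-\alpha}$. The analytic Fredholm theorem gives the first claim. The second follows from Lemma \ref{lem:free}, by induction on $s$ and along Jordan chains.
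\end{proof}

\noindent\underline{\emph{Translation modes}}. Let $\mathfrak a=\{a\in\R^{1+n}:\sigma a=a\}$, which has dimension $k+1$. For $a\in\mathfrak a$, let $U_a=(a\cdot\partial_zU)[-A]$. These data are odd, and differentiating \eqref{dss} gives
$$M_nU_a=LU_a .$$
As $p\to\infty$, the first component of $U_a$ converges uniformly to $a\cdot\partial_zw(-A)$. The map $a\mapsto a\cdot\partial_zw(-A)$ is injective, because $\partial_tw=w$ is even under $x\mapsto-x$, while the spatial derivatives are odd under it and linearly independent. Hence $a\mapsto U_a$ is injective for large $p$.

\begin{proposition}[Translations grow fastest]\label{prop:gap}
For large odd $p$, the generalized eigenspace of $M_n$ for the eigenvalue $L$ is $\{U_a:a\in\mathfrak a\}$. Every other point of the spectrum satisfies $|\mu|<L$.
\end{proposition}

\begin{proof}
By \eqref{lin} and $W_p\to w$, we have $M_n/L\to\T_w$ in operator norm. On odd functions $\T_w=\mathcal P\mathcal Q$, where
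$$\mathcal Qh(\omega)=h(-R,R\omega,0),\qquad\mathcal P\psi=\frac{e^t}{\varphi(R)}\int\big(e^{\omega\cdot x'}-e^{\omega\cdot x''}\big)\psi(\omega)\,d\omega .$$
The nonzero spectrum of $\T_w$, with algebraic multiplicities, is that of the compact self-adjoint operator on $L^2(\mathbb S^{k-1})$ given by
\begin{equation}\label{QP}
\mathcal Q\mathcal P\psi(\theta)=\frac1{I(R)-1}\int\big(e^{R\omega\cdot\theta}-1\big)\psi(\omega)\,d\omega .
\end{equation}

Constants have eigenvalue $1$. By the Funk--Hecke formula, spherical harmonics of degree $\ell\ge1$ have eigenvalue $I_\ell(R)/(I(R)-1)$, where
$$I_\ell(r)=\Gamma(k/2)\,(2/r)^{k/2-1}\,\mathbf I_{\ell+k/2-1}(r)$$
and $\mathbf I_\nu$ is the modified Bessel function. Since $I_1=I'$, \eqref{null} shows that the eigenvalue for $\ell=1$ is exactly $1$. For fixed $r>0$, $\mathbf I_\nu(r)$ is positive and strictly decreasing in $\nu>0$ \cite[\S10.37]{DLMF}. So $1$ has multiplicity $k+1$, and the rest of the spectrum lies in $[0,\theta_0]$ with $\theta_0=I_2(R)/I_1(R)<1$.

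By the stability of Riesz projections \cite[Chapter IV, \S3]{Ka}, for large $p$ the spectrum of $M_n/L$ in $\{|\mu|\ge\frac{1+\theta_0}2\}$ has total algebraic multiplicity $k+1$. The eigenvectors $U_a$ account for all of it.
\end{proof}

From now on $p$ is fixed. Let $F$ be the real form of the sum of the generalized eigenspaces of $M_n$ with $1\le|\mu|<L$. By Lemma \ref{lem:compact}, $F$ has a finite basis $\psi_1,\dots,\psi_K$ of smooth odd data. We set
$$d_0(p)=n+\max(K,1).$$
Let $d=n+m\ge d_0(p)$ and $s=d+1$. The odd subspace of $X_d^s$ splits as $E^u\oplus E^s$. Here $E^u$ corresponds to the spectrum of $M_d$ in $\{|\mu|\ge1\}$, and $M_d$ has spectral radius less than $1$ on $E^s$. Let $P^u$ and $P^s$ be the projections.

\begin{proposition}[Adding dimensions]\label{prop:dim}
The linear map
$$\mathcal L:\mathfrak a\times\mathfrak a^m\times\R^K\to E^u,\qquad\mathcal L(a,b,\nu)=U_a+\sum_{i=1}^my_iU_{b_i}+\sum_{i=1}^K\nu_i\psi_i,$$
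is an isomorphism. Moreover $y_i\psi_i\in E^s$ for $1\le i\le K$.
\end{proposition}

\begin{proof}
The potential $U^{p-1}$ does not depend on $y$, and $\Delta_yy_i=0$. Hence for smooth data $h=h(x)$,
\begin{equation}\label{shift}
M_dh=M_nh,\qquad M_d(y_ih)=L^{-1}y_iM_nh .
\end{equation}
This shows that $\mathcal L$ takes values in $E^u$. It also shows that $M_d$ has spectral radius less than $1$ on $y_iF$, so $y_iF\subset E^s$. Injectivity of $\mathcal L$ is clear.

To prove surjectivity, let $h\ne0$ be a generalized eigenvector of $M_d$ with $|\mu|\ge1$. It is smooth by Lemma \ref{lem:compact}. Since $\partial_{y_i}M_d=L^{-1}M_d\partial_{y_i}$, each $\partial_y^\beta h$ is either zero or a generalized eigenvector for $L^{|\beta|}\mu$. As $M_d$ is bounded, $h$ is a polynomial in $y$. Let $j$ be its degree.

The nonzero derivatives $\partial_y^\beta h$ with $|\beta|=j$ do not depend on $y$. They are therefore generalized eigenvectors of $M_n$ for $L^j\mu$. Proposition \ref{prop:gap} forces $j\le1$. If $j=1$, it also forces $\mu=1$ and $\partial_{y_i}h=U_{b_i}$ for some $b_i$.

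After subtracting $\sum y_iU_{b_i}$, we are left with a generalized eigenvector which does not depend on $y$. It belongs to the span of $F$ and the $U_a$.
\end{proof}

We can now explain the role of the reflection. On even functions, the kernel $e^{R\omega\cdot\theta}-1$ in \eqref{QP} becomes $e^{R\omega\cdot\theta}+1$. This gives the simple eigenvalue $\rho=\frac{I(R)+1}{I(R)-1}>1$. By \eqref{lin}, $M_n$ then has an even eigenvector $\phi$ with multiplier $(\rho+o(1))L$. By \eqref{shift}, every $y_i\phi$ is unstable, so the argument below does not extend to data without symmetry.

\section{Stability}

\subsection{The strong stable manifold}
For small odd $h\in X_d^s$, let $u$ solve \eqref{nlw} with $u[-A]=U[-A]+h$. It exists on $\C_d[-A,-A/L]$. The return map
$$\mathcal R(h)=(\Z_Lu)[-A]-U[-A]=M_dh+N(h)$$
is smooth near $0$, with $N(0)=0$ and $DN(0)=0$.

\begin{lemma}[Strong stable manifold]\label{lem:stable}
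There exist $\theta<1$ and a continuous map $\Gamma$ from a ball around $0$ in $E^s$ to $E^u$, with $\|\Gamma(h)\|\lesssim\|h\|^2$, such that
$$\|\mathcal R^j(h+\Gamma(h))\|\lesssim\theta^j\|h\|\qquad\text{for all }j\ge0 .$$
\end{lemma}

\begin{proof}
We use the Lyapunov--Perron method. Choose $\theta_1<\theta<1$ with $\|M_d^jP^s\|\lesssim\theta_1^j$. Since $M_d$ is invertible on $E^u$ with spectrum in $\{|\mu|\ge1\}$, we also have $\|(M_d|_{E^u})^{-j}\|\lesssim\theta^{-j}$. Consider the system
$$h_j=M_d^jh+\sum_{i<j}M_d^{j-1-i}P^sN(h_i)-\sum_{i\ge j}(M_d|_{E^u})^{j-1-i}P^uN(h_i),\qquad j\ge0 .$$
For small $h\in E^s$, the right-hand side is a contraction on a ball of radius $C\|h\|$ for the norm $\sup_j\theta^{-j}\|h_j\|$. Its fixed point is an orbit of $\mathcal R$ and depends continuously on $h$. We set $\Gamma(h)=P^uh_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We place the initial time at $t=-A$.

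\textbf{Step 1} (The reference data). Extend $U[-A]$ and the $\psi_i$ to odd data in $C_c^\infty(\R^n)^2$, keeping the same notation. Let $\chi_1\in C_c^\infty(\R^m)$ equal $1$ for $|y|\le A+3$, and define
$$f^\varepsilon=\chi_1(y)\Big(U[-A]+\varepsilon\sum_{i=1}^Ky_i\psi_i\Big).$$
For $|\varepsilon|\le1$, the solution $u^\varepsilon$ with these data exists on a fixed slab $|t+A|\le\tau_0\le1$ and is smooth in $(\varepsilon,t,x,y)$. In the part of the slab where $|y|\le A+2$, the solution $u^0$ does not depend on $y$.

\textbf{Step 2} (The action of the Poincar\'e group). Let $\zeta=(a,b,\nu)$ range over the closed unit ball $\mathbb B$ of $\mathfrak a\times\mathfrak a^m\times\R^K$. We regard $\nu$ as an element of $\R^m$ by adding zeros. Let $\langle\cdot,\cdot\rangle$ be the Minkowski product on $\R^{1+n}$, with signature $(-,+,\dots,+)$. The linear map
$$B_b(z,y)=\Big(\sum_{i=1}^my_ib_i,\ -\big(\langle b_i,z\rangle\big)_{1\le i\le m}\Big)$$
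is an infinitesimal Lorentz transformation which commutes with $\sigma$. So
$$g_{\varepsilon,\zeta}(z,y)=e^{\varepsilon B_b}(z,y)+(\varepsilon a,\nu)$$
is a Poincar\'e transformation which commutes with $\sigma$.

For small $\varepsilon$, define the odd data
$$h(\varepsilon,\zeta)=(u^\varepsilon\circ g_{\varepsilon,\zeta})[-A]-U[-A]\in X_d^s .$$
The translation by $\nu$ leaves $u^0$ unchanged near $\{-A\}\times\overline{B_A}$, so $h(0,\zeta)=0$. Differentiating in $\varepsilon$ gives, uniformly on $\mathbb B$,
$$h(\varepsilon,\zeta)=\varepsilon\Big(U_a+\sum_{i=1}^my_iU_{b_i}+\sum_{i=1}^K(y_i+\nu_i)\psi_i\Big)+O(\varepsilon^2).$$
By Proposition \ref{prop:dim}, $P^uh=\varepsilon\mathcal L\zeta+O(\varepsilon^2)$ and $\|P^sh\|=O(\varepsilon)$. Set $G(h)=P^uh-\Gamma(P^sh)$. Then
$$\varepsilon^{-1}\mathcal L^{-1}G\big(h(\varepsilon,\zeta)\big)=\zeta+O(\varepsilon).$$
Fix $\varepsilon>0$ so small that this error is at most $\frac14$, and let $f_*=f^\varepsilon$.

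\textbf{Step 3} (Arbitrary odd perturbations). Let $f$ be odd and within $\varepsilon_*$ of $f_*$ in $H^{2d+4}\times H^{2d+3}$, and let $u$ be its solution. As $\varepsilon_*\to0$, $u$ exists on the slab and converges to $u^\varepsilon$ in $C^{s+1}$, by the Cauchy theory and Sobolev embedding. Therefore
$$h_f(\zeta)=(u\circ g_{\varepsilon,\zeta})[-A]-U[-A]$$
is continuous in $\zeta$ and uniformly close to $h(\varepsilon,\zeta)$ in $X_d^s$. For small $\varepsilon_*$, the map
$$\zeta\mapsto\zeta-\varepsilon^{-1}\mathcal L^{-1}G(h_f(\zeta))$$
sends $\mathbb B$ continuously into itself. Brouwer's theorem gives $\zeta\in\mathbb B$ with $G(h_f(\zeta))=0$. Let $g=g_{\varepsilon,\zeta}$.

\textbf{Step 4} (Conclusion). By Lemma \ref{lem:stable}, the solution with data $(u\circ g)[-A]$ exists on $\C_d[-A,-A/L^j]$ for every $j$, and
$$\big\|\big(\Z_L^j(u\circ g)\big)[-A]-U[-A]\big\|_{X_d^s}\lesssim\theta^j .$$
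Lipschitz dependence on the data over one period, Sobolev embedding and \eqref{dss} then give \eqref{conv} with $\vartheta=\log(1/\theta)/\log L$.

Since $U$ is nonzero and satisfies \eqref{dss}, this solution is unbounded near the vertex. If $u$ were global forward in time, then $u\circ g$ would be bounded on the compact set $\C_d[-A,0]$. By uniqueness in the cone it would also coincide with the unbounded solution just found. This contradiction proves Theorem \ref{thm2}.\qed

\end{document}
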